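\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{refTheorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Example}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\calT}{\mathcal T}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\tall}{\mathrm{tall}}
\newcommand{\short}{\mathrm{short}}
\newcommand{\inv}{^{-1}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Int}{int}
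\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Classification of complexity one spaces]
{Classification of Hamiltonian torus actions of complexity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify Hamiltonian torus actions of complexity one on connected
manifolds that are compact or, more generally, have a moment map that is
proper to a convex open set. Reduced spaces are allowed to be single points,
so the ``tall'' hypothesis in the classification of Karshon and Tolman is
removed. We give complete invariants and determine which values they take.
In particular, a complexity one space is determined by its tall part, as
Karshon and Tolman conjectured.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T$ be a compact torus with Lie algebra $\ft$ and integral lattice
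$\ell\subset\ft$. A \textbf{Hamiltonian $T$-manifold} $(M,\omega,\Phi)$ is a
symplectic manifold with an effective $T$-action and a moment map
$\Phi\colon M\to\ft^*$. It has \textbf{complexity one} if
$\dim M=2\dim T+2$. If in addition $M$ is connected and $\Phi$ is proper as
a map to a convex open set $\calT\subset\ft^*$, we call it a
\textbf{complexity one space} over $\calT$. For compact $M$ one can take
$\calT=\ft^*$. \textbf{Isomorphisms} are equivariant symplectomorphisms that
intertwine the moment maps.

For $\alpha$ in the moment image $\Delta=\Phi(M)$, the reduced space
$\Phi\inv(\alpha)/T$ is either a closed connected oriented surface or a
point. We call $\alpha$, and the orbits over it, \textbf{tall} in the first
case and \textbf{short} in the second, and we write
$\Delta=\Delta_\tall\sqcup\Delta_\short$. The \textbf{tall part} of $M$ is
$\Phi\inv(\Delta_\tall)$, and $M$ is \textbf{tall} if $\Delta_\short$ is
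empty.

Karshon and Tolman classified the tall spaces. They proved uniqueness
in~\cite{KT03} and existence in~\cite{KT14}. Tallness is a strong
restriction: it excludes every compact space with isolated fixed points, such
as the manifold of flags in $\C^3$ or the Grassmannian of planes in $\C^4$.
In the introduction to~\cite{KT03} they conjectured that two complexity one
spaces are isomorphic whenever their tall parts are. In this paper we prove
that conjecture, and we prove both uniqueness and existence for all
complexity one spaces.

Compact spaces of complexity zero were classified by Delzant~\cite{De}. For
complexity one spaces that need not be tall, Karshon settled the compact four
dimensional case~\cite{Ka}. In higher dimensions, Karshon and Tolman proved
uniqueness over small subsets of $\ft^*$ and for centered spaces~\cite{KT01},
and they described the topology of the quotient~\cite{KT20}. Goertsches,
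Konstantis and Zoller~\cite{GKZ} showed that the GKM graph determines the
diffeomorphism type of a simply connected six dimensional GKM manifold with
connected stabilizers. Recent work treats monotone tall spaces~\cite{CSS},
skeleta of tall spaces~\cite{Liu1}, and skeleta and toric extensions of
spaces whose boundary values are all short~\cite{Liu2}.

Our invariants are those of \cite{KT03}, applied to the tall part.
We write $Q=M/T$, and $\mu\colon Q\to\calT$ for the map induced by $\Phi$.
The \textbf{Duistermaat--Heckman function} $\rho\colon\Delta\to[0,\infty)$ is
the continuous density of the push-forward of Liouville measure, with
Lebesgue measure normalized by the weight lattice. It vanishes exactly on
$\Delta_\short$. The \textbf{label} of an orbit is its stabilizer together
with the isomorphism class of its symplectic isotropy representation. A tall
orbit is \textbf{exceptional} if all other nearby orbits in its level set
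have smaller stabilizers. The \textbf{skeleton} $S\subset Q$ is the set of
tall exceptional orbits, together with their labels and the map $\mu$. An
isomorphism of skeleta is a homeomorphism that preserves the labels
and~$\mu$.

A \textbf{painting} of $S$ is a continuous map $f$ from $S$ to a closed
connected oriented surface $\Sigma$ such that $(\mu,f)$ is injective. Two
paintings are \textbf{equivalent} if they become homotopic through paintings
after the skeleta are identified by an isomorphism and the surfaces by an
orientation preserving homeomorphism. The quotient $Q_\tall$ of the tall part
is a trivial oriented surface bundle over $\Delta_\tall$. A trivialization
$(\mu,f)\colon Q_\tall\to\Delta_\tall\times\Sigma$ restricts to a painting
of $S$, whose equivalence class depends only on $M$
(Lemma~\ref{trivial}). The \textbf{genus} of $M$ is that of $\Sigma$. Note
that no condition is imposed on paintings, or on their homotopies, as one
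approaches $\Delta_\short$.

\subsection*{The uniqueness theorem}

A \textbf{labelled homeomorphism} between quotients is a homeomorphism that
preserves $\mu$, the labels, and the orientations of the two dimensional
fibres of $\mu$.

\begin{Theorem}[Uniqueness]\label{uniqueness}
For complexity one spaces $M$ and $M'$ over $\calT$, the following are
equivalent.
\begin{enumerate}
\item[(a)] $M$ and $M'$ are isomorphic.
\item[(b)] Their tall parts are isomorphic.
\item[(c)] They have the same moment image, Duistermaat--Heckman function
and genus, and their paintings are equivalent.
\item[(d)] They have the same Duistermaat--Heckman function, and there is a
labelled homeomorphism $M/T\to M'/T$.
\end{enumerate}
\end{Theorem}

The implication (b)$\Rightarrow$(a) is the conjecture mentioned above. In
two situations fewer invariants are needed.

\begin{Corollary}\label{rigid}
Two complexity one spaces over $\calT$ that are not tall are isomorphic if
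and only if there is a labelled homeomorphism between their quotients.
\end{Corollary}

\begin{Corollary}\label{six}
Let $M$ be a compact connected six dimensional Hamiltonian $T^2$-manifold
with isolated fixed points and connected stabilizers. Assume that no two of
the two-spheres that are fixed by subcircles have moment images with more
than one point in common. Then, among all complexity one spaces over $\ft^*$,
$M$ is determined up to isomorphism by its Duistermaat--Heckman function and
its skeleton.
\end{Corollary}

\subsection*{The existence theorem}

To say which invariants occur we need the local models. Fix an inner product
on $\ft$. Let $H\subset T$ be a closed subgroup of dimension $h$, embedded in
$(S^1)^{h+1}$ as the kernel of a character
$a\mapsto a^\xi=\prod_k a_k^{\xi_k}$, where $0\neq\xi\in\Z^{h+1}$. Let
$\eta_0,\dots,\eta_h\in\fh^*\subset\ft^*$ be its weights on $\C^{h+1}$, and
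let $\fh^0\subset\ft^*$ be the annihilator of $\fh$. The corresponding
\textbf{model at $\alpha\in\ft^*$} is
\[
 Y=T\times_H\C^{h+1}\times\fh^0,\qquad
 \Phi_Y[t,z,\nu]=\alpha+\sum_k s_k\eta_k+\nu,
\]
where $s_k=\pi|z_k|^2$. An orbit over $\alpha$ in a complexity one space has
a neighbourhood isomorphic to a neighbourhood of $\{[t,0,0]\}$ in a model at
$\alpha$, and its label determines that model up to the order of the
coordinates. The vector $\xi$ is unique up to sign. The model is
\textbf{short} if $\xi$ has entries of both signs. Otherwise it is
\textbf{tall}, and we take $\xi\ge0$. Let $I_+$, $I_-$ and $I_0$ be the sets
of indices $k$ for which $\xi_k$ is positive, negative and zero.

The torus $G=T\times_H(S^1)^{h+1}$ acts on $Y$, and its character
$[t,a]\mapsto a^\xi$ has kernel $T$. Choose a splitting $G=T\times S^1$ in
which this character is the second projection. The $k$th coordinate circle
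of $(S^1)^{h+1}$ then corresponds to a lattice vector
$(u_k,\xi_k)\in\ell\oplus\Z$. Put
\begin{equation}\label{m}
 m_Y^\pm(\beta)=\min_{k\in I_\pm}
 \frac{\langle\beta-\alpha,u_k\rangle}{|\xi_k|}.
\end{equation}
Another splitting replaces every $u_k$ by $u_k+\xi_kb$ for some $b\in\ell$,
and so it adds $\pm\langle\beta-\alpha,b\rangle$ to $m_Y^\pm$.

An abstract \textbf{skeleton} over an open set $O\subset\ft^*$ is a labelled
topological space with a proper map $\mu$ to $O$ that is locally isomorphic
to open subsets of skeleta of tall models. (This is a ``tall skeleton'' in
the terminology of \cite{KT14}.) A \textbf{Delzant cone} at $\alpha$ is a set
$\{\beta\mid\langle\beta-\alpha,b_i\rangle\ge0\text{ for all }i\}$, where the
$b_i$ form part of a basis of $\ell$. An affine function on $\ft^*$ is
\textbf{integral} if its linear part lies in $\ell$.

\begin{Definition}\label{compatible}
Let $\Delta$ be a nonempty convex closed subset of $\calT$, let
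$\rho\colon\Delta\to[0,\infty)$ be continuous, and let $S$ be a skeleton over
$\calT\ssm\rho\inv(0)$ with $\mu(S)\subset\Delta$. The triple
$(\Delta,\rho,S)$ is \textbf{compatible} if the following hold at each
$\alpha\in\Delta$.
\begin{enumerate}
\item[(T)] If $\rho(\alpha)>0$, then near $\alpha$ the set $\Delta$ agrees
with a Delzant cone at $\alpha$; this cone is the moment image of the model
$Y_s$ of each $s\in S$ over $\alpha$; and $\rho-\sum_s m^+_{Y_s}$, summed
over these $s$, is integral affine near $\alpha$.
\item[(S)] If $\rho(\alpha)=0$, then there is a short model $Y$ at $\alpha$
such that, over a neighbourhood of $\alpha$, the set $\Delta$ is the moment
image of $Y$, the function $\rho$ is $m_Y^++m_Y^-$, and $S$ is isomorphic to
the skeleton of $Y$.
\end{enumerate}
\end{Definition}

Condition (T) is the compatibility condition of \cite{KT14}. By Section~8 of
that paper, the ``Duistermaat--Heckman functions for truncations'' of a tall
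model $Y$ are the functions $m_Y^+$ plus positive constants.

\begin{Theorem}[Existence]\label{existence}
Let $\calT\subset\ft^*$ be convex and open.
\begin{enumerate}
\item The moment image, Duistermaat--Heckman function and skeleton of a
complexity one space over $\calT$ form a compatible triple. If the space is
not tall, its genus is zero.
\item Let $(\Delta,\rho,S)$ be a compatible triple and $f\colon S\to\Sigma$ a
painting, where $\Sigma$ is a sphere if $\rho$ vanishes somewhere. Then some
complexity one space over $\calT$ has moment image $\Delta$,
Duistermaat--Heckman function $\rho$, and a painting equivalent to $f$.
\end{enumerate}
\end{Theorem}

The painting is still needed for spaces that are not tall, as the following
variant of \cite[Example~1.12]{KT14} shows.

\begin{Example}
The inequalities
\[
 1\le z\le4,\qquad |y_i|\le z\ \ (i=1,2,3),\qquad |y_1|\le2,\qquad|y_2|\le3
\]
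define a Delzant polytope in $\R^4$. Restrict the action on its toric
manifold to the three-torus with moment map $(y_1,y_2,y_3)$. We get a
complexity one space with $\Delta=[-2,2]\times[-3,3]\times[-4,4]$ and
$\rho=4-\max(1,|y_1|,|y_2|,|y_3|)$. The facets $y_3=\pm4$ are short. The map
$\mu$ identifies the skeleton with the set of $y\in\Delta_\tall$ at which the
largest of the seven numbers $1,\pm y_1,\pm y_2,\pm y_3$ occurs at least
twice. This set deformation retracts radially onto the boundary of
$[-1,1]^3$. Since $\mu$ is injective on $S$, every map $S\to S^2$ is a
painting, and paintings are classified by their degree. Hence the isomorphism
classes of spaces with this $\rho$ and this skeleton are in bijection
with~$\Z$.
\end{Example}

Both theorems rest on a smoothing theorem (Theorem~\ref{smoothing}): every
labelled homeomorphism is isotopic to one that lifts locally to equivariant
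diffeomorphisms. Short fibres cause no difficulty for homeomorphisms, because
a fibre preserving homeomorphism of the tall parts extends over them
automatically. We smooth the homeomorphism over one stratum of $\Delta$ at a
time. Transversally to a stratum we compare two contractions. Smooth maps are
rescaled towards the stratum, and become linear. Homeomorphisms are
contracted onto a single tall fibre, which for a short stratum lies slightly
off the stratum. Classical theorems on surfaces show that the two resulting
groups have the same weak homotopy type.

Several ingredients are due to Karshon and Tolman. The passage between
symplectic manifolds and their quotients, and local existence at tall values,
are quoted from \cite{KT01,KT14}. Our charts at tall values are a version of
the local trivializations in \cite{KT01}. The idea of deforming maps to
rotations near exceptional orbits comes from \cite{KT03}, where it is also
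predicted that the short case would need a form of Smale's theorem on
$\Diff(S^2)$. We do not use the global uniqueness and existence theorems for
tall spaces, so we also obtain new proofs of these.

Section~\ref{sec:background} collects the results that we quote and describes
the models. Part~I is devoted to the smoothing theorem. We construct charts
in Section~\ref{sec:charts}, deform maps to a normal form in
Section~\ref{sec:straight}, and carry out the induction over strata in
Section~\ref{sec:smoothing}. Part~II contains the classification.
Section~\ref{sec:paintings} turns homotopies of paintings into
homeomorphisms, Section~\ref{sec:short} recovers the labels of short orbits
from the tall part, and Section~\ref{sec:proofs} proves the results stated
above.

\section{Background on complexity one spaces}\label{sec:background}

We use without comment the local normal form theorem \cite{GS,Ma} and the
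convexity, connectedness and stability properties of proper moment maps; see
\cite[Section~2]{KT14}. In particular, the restriction of a complexity one
space to a convex open set is a complexity one space or is empty, and near
$\alpha$ the set $\Delta$ agrees with the moment image of the model of any
orbit over $\alpha$. By \cite[Corollary~2.4]{KT14}, $\Delta_\short$ is a union
of closed faces of $\Delta$. Hence $\Delta_\tall$ is convex. We write $Q|_U$
for $\mu\inv(U)$.

\subsection*{Quoted results}

A \textbf{$\Phi$-$T$-diffeomorphism} is an orientation preserving equivariant
diffeomorphism that intertwines the moment maps. A
\textbf{$\Phi$-diffeomorphism} is a homeomorphism between open subsets of
quotients that lifts to a $\Phi$-$T$-diffeomorphism near each orbit. By
\cite[Lemma~4.10]{KT01} this agrees with the definition in \cite{KT01,KT14}.
A $\Phi$-diffeomorphism preserves the orientations of the fibres. It also
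preserves labels, because the segment joining $\omega$ to the pullback of
$\omega'$ by a lift consists of symplectic forms \cite[Lemma~5.2]{KT14}.

\begin{refTheorem}[Karshon--Tolman]\label{KT}\
\begin{enumerate}
\item Two complexity one spaces over $\calT$ with the same
Duistermaat--Heckman function and $\Phi$-diffeomorphic quotients are
isomorphic.
\item Let $\Delta$ be a nonempty convex subset of $\calT$ and $\rho$ a
function on $\Delta$. Cover $\calT$ by convex open sets $U$. For each $U$
that meets $\Delta$, let $M_U$ be a complexity one space over $U$ with moment
image $\Delta\cap U$ and Duistermaat--Heckman function $\rho$. Let $f_{UV}$
be $\Phi$-diffeomorphisms between the quotients over the sets $U\cap V$ that
satisfy the cocycle condition. Then there is a complexity one space $M$ over
$\calT$ with Duistermaat--Heckman function $\rho$, together with
$\Phi$-diffeomorphisms $(M/T)|_U\to M_U/T$ whose transition maps are the
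$f_{UV}$.
\item The moment image, Duistermaat--Heckman function and skeleton of a tall
space form a compatible triple, with $\rho>0$. Conversely, given a compatible
triple with $\rho>0$, a point of $\Delta$, and $g\ge0$, the triple is
realized over some convex neighbourhood of that point by a tall space of
genus $g$.
\end{enumerate}
\end{refTheorem}

Part (1) is \cite[Propositions~3.3 and~4.2]{KT01}; their cohomological
hypothesis holds for all complexity one spaces by
\cite[Proposition~3.3]{KT14}. Part (2) is
\cite[Propositions~4.3 and~5.1]{KT14}: the first glues the $M_U$ to a
$T$-manifold and the second supplies the symplectic form. Neither proposition
assumes tallness. They are stated for positive $\rho$, but there $\rho$
matters only up to a null set, and $\Delta_\short$ is null. Part (3) is
\cite[Lemmas~7.2 and~7.4, Propositions~9.2 and~9.10]{KT14}.

We also need the following classical result. A superscript $+$ indicates
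orientation preserving maps.

\begin{refTheorem}[\cite{Kn,Sm,Ha1,Ha2,EE,Ep}]\label{surfaces}
For a closed oriented surface $\Sigma$, the inclusion
$\Diff^+(\Sigma)\to\Homeo^+(\Sigma)$ is a weak homotopy equivalence. So is
$\SO(3)\to\Homeo^+(S^2)$.
\end{refTheorem}

Evaluation at distinct points $p_1,\dots,p_n$ fibres both groups over the
configuration space of $\Sigma$. So the first statement also holds for the
subgroups that fix each $p_i$. The spaces of one point and of two distinct
ordered points in $S^2$ are both homotopy equivalent to $\SO(3)/\SO(2)$.
Hence the rotations $w\mapsto cw$, $|c|=1$, include by a weak homotopy
equivalence into the subgroup of $\Homeo^+(\CP^1)$ that fixes $0$, or
$\infty$, or both.

\subsection*{The models}

Write $\xi=\xi^+-\xi^-$ for the decomposition into positive and negative
parts, $|\xi|=\sum|\xi_k|$, and $e_k$ for the standard basis of $\Z^{h+1}$.

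A non-exceptional tall orbit has $\xi=e_k$, and its model is $M_C\times\C$,
where $M_C$ is the toric $T$-manifold of the Delzant cone $C$ that agrees
with $\Delta$ near the given value \cite[Lemma~7.1]{KT14}. So its label is
determined by $\Delta$. The invariant smooth functions on this model are the
smooth functions on $C\times\C$ \cite{Sch}. Therefore the non-exceptional tall
orbits form a manifold with corners, on which $\mu$ is locally the projection
$C\times\C\to C$. The $\Phi$-diffeomorphisms between its open subsets are the
diffeomorphisms that preserve $\mu$ and the orientation of the fibres: such a
map lifts by acting on the factor $\C$ alone. The same holds with parameters.

For a general model put
\[
 w=z^{\xi^+}/z^{\xi^-},\qquad r=\sum_k\xi^-_k\eta_k=\sum_k\xi^+_k\eta_k .
\]
Thus $r=0$ if the model is tall. Parts (1)--(3) of the next lemma are
elementary and essentially known; compare \cite{KT01,Liu2}.

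\begin{Lemma}\label{model}
Let $Y$ be a model at $\alpha$, with moment image $C$.
\begin{enumerate}
\item If $Y$ is short, then $\Phi_Y$ is proper, the Duistermaat--Heckman
function is $\rho_Y=m_Y^++m_Y^-$,
\[
 C=\{\beta\mid\rho_Y(\beta)\ge0\text{ and }
 \langle\beta-\alpha,u_k\rangle\ge0\text{ for all }k\in I_0\},
\]
and $C_\tall$ is the part of $C$ where $\rho_Y>0$.
\item The map $(\mu,w)$ is a homeomorphism from $(Y/T)_\tall$ onto
$C\times\C$ if $Y$ is tall, and onto $C_\tall\times\CP^1$ if $Y$ is short. It
preserves the orientation of the fibres, and it is a diffeomorphism where
$w\ne0,\infty$.
\item The skeleton is $(S^+\times\{0\})\sqcup(S^-\times\{\infty\})$, where
$S^\pm$ is closed in $C_\tall$ and is nonempty exactly if $|\xi^\pm|\ge2$.
\item The set $C_\tall$, and each nonempty $S^\pm$, contains and is
star-shaped about every point $\alpha+\nu+\eps r$ with $\nu\in\fh^0$ and
$\eps>0$.
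\end{enumerate}
\end{Lemma}

\begin{proof}
The action of $G=T\times S^1$ on $Y$ is toric. Its moment map identifies
$Y/G$ with the set of $(\beta,\sigma)\in\ft^*\times\R$ for which all the
numbers $s_k=\langle\beta-\alpha,u_k\rangle+\xi_k\sigma$ are non-negative,
and it pushes Liouville measure to Lebesgue measure. If the inequalities with
$k\in I_0$ hold, the fibre of this set over $\beta$ is the interval
$-m_Y^+(\beta)\le\sigma\le m_Y^-(\beta)$, where $m_Y^-=\infty$ for a tall
model. This gives (1).

In the interior of such an interval,
$\frac{d}{d\sigma}\log|w|^2=\sum_{k\notin I_0}\xi_k^2/s_k>0$, and $|w|$ runs
from $0$ to $\infty$. Over an interior point lies a circle of $T$-orbits,
parametrized by $\arg w$; over an endpoint lies one $T$-orbit. So $(\mu,w)$
is a continuous bijection, and a diffeomorphism where $w\neq0,\infty$. It is
proper, hence a homeomorphism. It preserves orientations because $w$ is
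holomorphic in $z$. This gives (2).

Given $[t,z,\nu]$, let $J=\{k\mid z_k=0\}$. Its stabilizer is the kernel of
$a\mapsto a^{\xi}$ on $(S^1)^J$. If $\xi|_J=0$, the orbit is tall and
non-exceptional. Otherwise the stabilizer has dimension $|J|-1$ and the model
of the orbit has exponent vector $\xi|_J$. Hence $S^+$ consists of the points
$\alpha+\sum s_k\eta_k+\nu$ for which $s\geq 0$ satisfies
\[
 s_k>0\text{ for all }k\in I_-,\qquad\sum_{k\in I_+,\ s_k=0}\xi_k\ge2,
\]
and symmetrically for $S^-$. This gives (3). These conditions are preserved
when $s$ is replaced by a convex combination of $s$ and $\eps\xi^-$. The same
holds for $S^-$ with $\eps\xi^+$, and $C_\tall$ is convex. This gives~(4).
\end{proof}

\section*{Part I: Smoothing}

\section{Local structure of the quotient}\label{sec:charts}

For the existence theorem we need objects that are quotients only locally.
A \textbf{labelled space} over an open set $O\subset\ft^*$ is a Hausdorff
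space $Q$ with a proper map $\mu\colon Q\to O$, a label at each point, and an
orientation of each fibre that is a surface. A \textbf{smooth structure} on
$Q$ is a family of labelled homeomorphisms $M_U/T\to Q|_U$ whose transition
maps are $\Phi$-diffeomorphisms, where the $U\subset O$ are convex open sets
that cover $\Delta=\mu(Q)$ and $M_U$ is a complexity one space over $U$. We
call a labelled space with a smooth structure a \textbf{smooth quotient}.

A labelled homeomorphism between smooth quotients is \textbf{smooth over} an
open set if it is a $\Phi$-diffeomorphism there. It is \textbf{smooth near}
$B\subset O$ if it is smooth over a neighbourhood of $B$. An \textbf{isotopy}
is a continuous family of labelled homeomorphisms, parametrized by
$\lambda\in[0,1]$. A family of $\Phi$-diffeomorphisms is \textbf{smooth} if,
locally in the orbit and in $\lambda$, it lifts to a smooth family of
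$\Phi$-$T$-diffeomorphisms. Concatenations of smooth families are always
reparametrized so as to be smooth.

\begin{Lemma}[Cutting off]\label{cutoff}
Let $\Theta\colon Q\to Q'$ be a labelled homeomorphism over $O$. Let
$F_\lambda$ be an isotopy over an open set $W\subset O$ with $F_0=\Theta$,
and let $\kappa\colon O\to[0,1]$ be continuous with compact support in $W$.
Then the maps $y\mapsto F_{\lambda\kappa(\mu(y))}(y)$, extended by $\Theta$,
form an isotopy over $O$. If $F_\lambda$ and $\kappa$ are smooth, these maps
are smooth wherever $\Theta$ is.
\end{Lemma}

\begin{proof}
Each map is a continuous bijection that commutes with the proper maps $\mu$,
so it is a homeomorphism. In the smooth case it has local lifts
$x\mapsto\tilde F_{\lambda\kappa(\Phi(x))}(x)$. A vector in the kernel of the
differential of such a lift lies in $\ker d\Phi$, since the lift preserves
$\Phi$. On $\ker d\Phi$ the differential agrees with that of one of the
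diffeomorphisms $\tilde F_{\lambda'}$. So the lifts are local
diffeomorphisms, and they preserve orientation by continuity in~$\lambda$.
\end{proof}

Let $Q$ be a smooth quotient. For $\alpha\in\Delta$ define
\[
 V_\alpha=\bigcap_{x\in\mu\inv(\alpha)}\fh_x^0,\qquad
 Z_d=\{\alpha\in\Delta\mid\dim V_\alpha\le d\},
\]
where $\fh_x$ is the Lie algebra of the stabilizer of $x$.

\begin{Lemma}\label{strata}
Each $Z_d$ is closed in $O$. If $\dim V_\alpha=d$, then $Z_d$ agrees with
$\alpha+V_\alpha$ near $\alpha$.
\end{Lemma}

\begin{proof}
Let $\beta\in\Delta$ be close to $\alpha$. By properness, each orbit $y$ over
$\beta$ lies in the model of an orbit $x$ over $\alpha$. In that model we see
that $\fh_y\subset\fh_x$ and $\beta-\alpha\in\fh_y^0$. Hence
$V_\beta\supset V_\alpha+\R(\beta-\alpha)$. Conversely, let
$\beta\in\alpha+V_\alpha$ be close to $\alpha$. Each of the finitely many
stabilizers that occur over $\alpha$ also occurs over $\beta$, at an orbit
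$\{[t,0,\beta-\alpha]\}$. So $\beta\in\Delta$ and $V_\beta=V_\alpha$. Both
claims follow.
\end{proof}

\begin{Lemma}[Charts]\label{chart}
Let $\alpha\in\Delta$ and $A=\alpha+V_\alpha$. For every sufficiently small
open ball $U$ centered at $\alpha$ there are a closed connected oriented
surface $\Sigma$ with distinct marked points $p_1,\dots,p_n$, subsets
$S_i\subset\Delta_\tall\cap U$, a vector $r\perp V_\alpha$, and a
homeomorphism
\[
 \tau\colon Q_\tall|_U\to(\Delta_\tall\cap U)\times\Sigma
\]
over $U$, orientation preserving on fibres, with the following properties.
\begin{enumerate}
\item The map $\tau$ takes the skeleton to $\bigsqcup_i S_i\times\{p_i\}$.
\item The set $\Delta_\tall\cap U$, and each $S_i$, contains and is
star-shaped about every point of $U$ of the form $a+\eps r$ with $a\in A$ and
$\eps>0$.
\item If $\alpha$ is short, then $Q|_U=(Y/T)|_U$ for a short model $Y$,
$\Sigma=\CP^1$, and $\tau=(\mu,w)$. The point $0$ is marked if
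$|\xi^+|\ge2$, and $\infty$ is marked if $|\xi^-|\ge2$.
\item If $\alpha$ is tall, then $r=0$, and the $p_i$ correspond to the
exceptional orbits over $\alpha$. Let $Y_i$ be their models, with functions
$w_i$. There is a coordinate disc about $p_i$ over which $\tau=(\mu,w_i)$,
and $\tau$ is a diffeomorphism off the sets $\{w_i=0\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\alpha$ is short, the fibre over $\alpha$ is one orbit and $\mu$ is
proper. So the normal form holds over a whole neighbourhood of $\alpha$,
$V_\alpha=\fh^0$, and Lemma~\ref{model} applies.

Let $\alpha$ be tall. By Lemma~\ref{model}(2), for small $\delta$ and $U$ the
normal form identifies the sets $\{\mu\in U,\ |w_i|<3\delta\}\subset Y_i/T$
with disjoint open subsets of $Q$. Since the skeleton is closed, we may
assume that these contain all exceptional orbits over $U$. Let $\Sigma$ be
the fibre over $\alpha$, with $w_i$ as a smooth coordinate at $p_i$. The
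complement of the sets $\{w_i=0\}$ in $Q|_U$ is a manifold with corners. On
it choose a connection for $\mu$ that is tangent to the level sets of $w_i$
where $|w_i|<2\delta$. Parallel transport along the segments from $\alpha$ in
$\Delta\cap U$ exists, because it preserves $w_i$ where $|w_i|$ is small and
the rest of the space is proper over $U$. It gives a trivialization that
equals $(\mu,w_i)$ for $0<|w_i|<\delta$, and so extends to the required
$\tau$. Property (2) follows from Lemma~\ref{model}(4), since
$V_\alpha\subset\fh_x^0$ for all $x$ over $\alpha$.
\end{proof}

\begin{Lemma}\label{compare}
Let $\Theta\colon Q\to Q'$ be a labelled homeomorphism of smooth quotients
and let $\alpha\in\Delta$. Over every sufficiently small ball $U$ centered at
$\alpha$ there is a $\Phi$-diffeomorphism $\Psi\colon Q|_U\to Q'|_U$ that
agrees with $\Theta$ on the skeleton.
\end{Lemma}

\begin{proof}
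Suppose that $\alpha$ is short. The two orbits over $\alpha$ have the same
label, so we can identify both spaces with $(Y/T)|_U$; let $\Psi$ be this
identification. The sets $S_i$ are connected, so we need only exclude that
$\Theta$ exchanges two components $S^+\times\{0\}$ and $S^-\times\{\infty\}$.
Over $\alpha+\eps r$, the orbit $w=0$ has stabilizer
$H\cap(S^1)^{I_+\cup I_0}$ and the orbit $w=\infty$ has stabilizer
$H\cap(S^1)^{I_-\cup I_0}$. These differ, because when $|\xi^+|\ge2$ the
group $H\cap(S^1)^{I_+}$ is not trivial.

Suppose that $\alpha$ is tall. Then $\Theta$ matches the exceptional orbits
over $\alpha$, and matching orbits have the same model $Y_i$. Take charts
$\tau$ and $\tau'$. Their surfaces have the same genus, so there is an
orientation preserving diffeomorphism $\varphi\colon\Sigma\to\Sigma'$ that
matches the marked points and the coordinates $w_i$ near them. Let
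$\Psi=(\tau')\inv\circ(\mathrm{id}\times\varphi)\circ\tau$. This is the
identity of $Y_i/T$ where $|w_i|$ is small, and elsewhere it is a
diffeomorphism of manifolds with corners. It agrees with $\Theta$ on the
skeleton because each $S_i$ is connected and contains $\alpha$.
\end{proof}

An isotopy is constant on the skeleton, since each fibre contains finitely
many exceptional orbits. So the same $\Psi$ serves for all maps isotopic to
$\Theta$.

\section{Straight maps}\label{sec:straight}

Throughout this section we fix a chart at $\alpha$ as in Lemma~\ref{chart},
and we let $\pr\colon\ft^*\to A$ be the orthogonal projection. A
\textbf{tube} is a set
$\{\beta\mid\pr\beta\in N,\ |\beta-\pr\beta|<\delta\}$ with $N$ open in $A$.

Let $\Theta$ be a labelled homeomorphism of $Q|_U$ that fixes the skeleton
pointwise. On the tall part it has the form
$(\beta,p)\mapsto(\beta,\theta_\beta(p))$, where
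\begin{equation}\label{theta}
 \begin{gathered}
 \theta\colon\Delta_\tall\cap U\to\Homeo^+(\Sigma)\text{ is continuous, and}\\
 \theta_\beta(p_i)=p_i\text{ for all }\beta\in S_i.
 \end{gathered}
\end{equation}
Conversely, every such $\theta$, over any open subset of $U$, defines a
labelled homeomorphism, and a homotopy of such maps defines an isotopy.
Indeed, the extension by the identity on the short fibres is continuous,
because $\mu$ is proper and these fibres are points.

For a model $Y$ with $|\xi|\ge2$, let $K_Y$ be the quotient by $H$ of the
centralizer of $H$ in $U(h+1)$. It acts faithfully on $Y/T$, through the
coordinate $w$. If $\xi=e_j-e_k$, it is the group $\SO(3)$ of all rotations
of $\CP^1$. In all other cases the characters of $H$ on the coordinate axes
are distinct, and $K_Y$ is the circle of rotations $w\mapsto cw$.

\begin{Definition}
A \textbf{standard family} $a\mapsto\varphi_a$ on an open subset of $A$ is
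\begin{itemize}
\item if $\alpha$ is short, a smooth map to $K_Y$;
\item if $\alpha$ is tall, a smooth family in $\Diff^+(\Sigma)$ which, near
each point $(a,p_i)$, has the form $w_i\mapsto c_i(a)w_i$ with $|c_i(a)|=1$.
\end{itemize}
The map $\Theta$ is \textbf{straight near} $B\subset A$ if there is a
standard family with $\theta_\beta=\varphi_{\pr\beta}$ for all tall $\beta$
in a neighbourhood of $B$.
\end{Definition}

A straight map is smooth, since a smooth map to $K_Y$ or $K_{Y_i}$ lifts
locally to the centralizer of the stabilizer, which acts on the model.

\begin{Lemma}\label{linearize}
Let $Y$ be a model at $\alpha$ with $|\xi|\ge2$ and $V_\alpha\subset\fh^0$.
Let $B\subset A$ be compact, and let $\tilde B\subset Y/T$ be the set of
orbits $\{[t,0,b-\alpha]\}$ with $b\in B$. Let $F$ be a $\Phi$-diffeomorphism
between neighbourhoods of $\tilde B$. Then, on some neighbourhood of
$\tilde B$, a smooth family of $\Phi$-diffeomorphisms that fix $\tilde B$
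joins $F$ to a map $y\mapsto\gamma(\pr\mu(y))\cdot y$, where $\gamma$ is a
smooth map to $K_Y$. If $Y$ is short, this family is a smooth isotopy over a
tube containing~$B$.
\end{Lemma}

\begin{proof}
Since $|\xi|\ge2$, no nonzero vector of $\C^{h+1}$ is fixed by $H$. So the
orbits $\{[t,0,\nu]\}$ are the only ones with stabilizer $H$, and $F$ fixes
them. Take a lift of $F$ near one of them. After multiplying it by a suitable
invariant $T$-valued function, obtained from a local section of $T\to T/H$,
we may assume that it commutes with the projection $Y\to T/H$. Since it also
preserves $\Phi_Y$, it has the form
\[
 [t,z,\nu]\mapsto[t,f(z,\nu),\nu].
\]
Here $f(\cdot,\nu)$ is $H$-equivariant, preserves the orientation and the map
$\sum s_k\eta_k$, and fixes $0$.

Write $\nu=\nu'+\nu''$ with $\nu'\in V_\alpha$ and $\nu''\perp V_\alpha$, so
that $\pr\Phi_Y=\alpha+\nu'$. For $0<\lambda\le1$ let
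$D_\lambda[t,z,\nu]=[t,\lambda z,\nu'+\lambda^2\nu'']$. This covers the map
$\beta\mapsto\pr\beta+\lambda^2(\beta-\pr\beta)$. So the maps
$D_\lambda\inv FD_\lambda$ are $\Phi$-diffeomorphisms, defined on any small
neighbourhood of $\tilde B$ that all the $D_\lambda$ map into itself. Their
local lifts are given by $\lambda\inv f(\lambda z,\nu'+\lambda^2\nu'')$,
which extends smoothly to $\lambda=0$ with value $L(\nu')z$, where
$L(\nu')=d_zf(0,\nu')$.

The map $L(\nu')$ lies in the group $\calL$ of orientation preserving real
linear automorphisms of $\C^{h+1}$ that commute with $H$ and preserve
$\sum s_k\eta_k$. We compute this group. The characters of $H$ on the $j$th
and $k$th axes, $j\neq k$, are equal only if $\pm\xi=e_j-e_k$, and are
conjugate only if $\xi=e_j+e_k$. The $k$th character is real only if
$\xi=2e_k$, and $\eta_k=0$ only if $\xi$ is a multiple of $e_k$. Hence
$\calL$ is the product of the circles that rotate the coordinate axes, except
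that it has one larger factor in the following cases:
\[
\begin{array}{ll}
 U(2)\text{ acting on }(z_j,z_k) & \text{if }\xi=e_j-e_k,\\
 U(1,1)\text{ acting on }(z_j,\bar z_k) & \text{if }\xi=e_j+e_k,\\
 \GL^+(2,\R)\text{ acting on }z_k & \text{if }\xi=2e_k,\\
 \C^\times\text{ acting on }z_k & \text{if }\xi=de_k,\ d\ge3.
\end{array}
\]
In every case the orthogonal elements of $\calL$ form the centralizer of $H$
in $U(h+1)$. Moreover, if $L=\tilde\gamma R$ is the polar decomposition of
$L\in\calL$, then $\tilde\gamma$ and all real powers of the positive part $R$
lie in $\calL$. The path $\tilde\gamma R^{1-\lambda}$ therefore joins $L$ to
a unitary element, within $\calL$ and smoothly in $L$.

It remains to see that this path is well defined on the quotient. Two lifts
of $F$ give linear maps that differ by an element of $\calL$ preserving every
$H$-orbit. Such an element is orthogonal and acts trivially on $w$, so it
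lies in $H$. Thus $R$, and the class $\gamma$ of $\tilde\gamma$ in $K_Y$, do
not depend on the lift.

If $Y$ is short, then $\Phi_Y$ is proper, and we can take the neighbourhood
to be the preimage of a tube. All the maps above are then bijective on each
fibre.
\end{proof}

\begin{Lemma}\label{straighten}
If $\Theta$ is smooth near a compact set $B\subset A\cap U$, then over some
neighbourhood of $B$ it is smoothly isotopic to a straight map.
\end{Lemma}

\begin{proof}
For short $\alpha$ this is Lemma~\ref{linearize}. Let $\alpha$ be tall.
Lemma~\ref{linearize}, applied to $Y_i$, gives a smooth family $F_\lambda$
near $B\times\{p_i\}$ with $F_0=\Theta$. We first extend
$G_\lambda=F_\lambda\circ\Theta\inv$ to an isotopy of whole fibres.

The velocity fields of the local lifts of $G_\lambda$ are invariant
time-dependent vector fields on open subsets of $Y_i$. They are annihilated
by $d\Phi$, and they all act in the same way on invariant functions. Patch
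them with an invariant partition of unity. Multiply the result by an
invariant function that equals $1$ near $B\times\{p_i\}$ and has compact
support over the coordinate disc about $p_i$. The flow $\psi_\lambda$ of this
vector field induces a smooth isotopy of $Q|_U$. Near $B\times\{p_i\}$ it
induces $G_\lambda$: for a local lift $\tilde G_\lambda$ and an invariant
function $v$, the $\lambda$-derivative of
$v\circ\tilde G_\lambda\inv\circ\psi_\lambda$ vanishes.

Compose $\Theta$ with these isotopies. We may now assume that, for all
$\beta\in\Delta$ in a tube containing $B$, the map $\theta_\beta$ is a
rotation $w_i\mapsto c_i(\pr\beta)w_i$ on a fixed disc about each $p_i$. By
Lemma~\ref{chart}(4), $\theta_\beta(p)$ is then smooth in $(\beta,p)$. The
family $\theta_{(1-\lambda)\beta+\lambda\pr\beta}$ is independent of
$\lambda$ on those discs, and elsewhere it is a smooth family of
diffeomorphisms of a manifold with corners. So it is a smooth isotopy, and it
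ends at a straight map.
\end{proof}

Let $\calH\subset\Homeo^+(\Sigma)$ be the subgroup that fixes each marked
point.

\begin{Lemma}\label{compress}
Let $B_0\subset N$ be compact subsets of $A$. Let $g$ be a continuous map
from a neighbourhood of $N$ in $A$ to $\calH$ that is a standard family near
$B_0$. Then, on some neighbourhood of $N$, the map $g$ is homotopic to a
standard family, relative to a neighbourhood of $B_0$.
\end{Lemma}

\begin{proof}
Let $\mathcal D=K_Y$ if $\alpha$ is short, and
$\mathcal D=\calH\cap\Diff^+(\Sigma)$, with the $C^\infty$ topology, if
$\alpha$ is tall. By Theorem~\ref{surfaces} and the remarks after it,
$\mathcal D\to\calH$ is a weak homotopy equivalence. In the short case this
uses that $K_Y=\SO(3)$ exactly when no point is marked.

Choose a compact polyhedral pair of neighbourhoods of $(N,B_0)$ such that $g$
is standard near the smaller one. Relative to the smaller one, $g$ is
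homotopic to a map into $\mathcal D$. By smooth approximation in the
parameter, relative to a neighbourhood of $B_0$, we obtain a smooth family
$\varphi_a$. This finishes the short case.

In the tall case, join $\varphi_a$ near $p_i$ to its derivative through the
maps $w_i\mapsto\lambda\inv\varphi_a(\lambda w_i)$, and join the derivative
to a rotation by polar decomposition. Extend this to $\Sigma$ by cutting off
its velocity field inside a small disc about $p_i$. For $a$ near $B_0$ the
map $\varphi_a$ is already a rotation on a fixed disc. If the cut-off takes
place inside that disc, the homotopy is stationary for these $a$.
\end{proof}

\section{The smoothing theorem}\label{sec:smoothing}

\begin{refTheorem}[Smoothing]\label{smoothing}
Every labelled homeomorphism $\Theta\colon Q\to Q'$ between smooth quotients
over an open set $O\subset\ft^*$ is isotopic to a $\Phi$-diffeomorphism.
\end{refTheorem}

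The main step is the following relative statement in one chart.

\begin{Proposition}\label{local}
Let $U$ be a ball centered at $\alpha$ as in Lemmas~\ref{chart}
and~\ref{compare}, and let $B\subset A\cap U$ be compact. Suppose that
$\Theta$ is smooth near a closed set $E\subset O$. Then $\Theta$ is isotopic
to a map that is smooth near $E\cup B$, by an isotopy that is stationary
except over a compact subset of $U\ssm E$.
\end{Proposition}

\begin{proof}
Using $\Psi$ from Lemma~\ref{compare}, we regard $\Theta$ over $U$ as a map
of the form~\eqref{theta}. Let $\Omega$ be the largest open set over which
$\Theta$ is smooth. The compact set $B\ssm\Omega$ is disjoint from $E$.
Choose compact neighbourhoods $N_1$ and $N_2$ of it in $A$ with
$N_1\subset\Int N_2$ and $N_2\subset U\ssm E$; interiors are taken in $A$.
The set
\[
 B_0=B\cap(N_2\ssm\Int N_1)
\]
is compact and lies in $(\Omega\cap U)\ssm E$. By Lemmas~\ref{straighten}
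and~\ref{cutoff}, we may assume that $\Theta$ is straight near $B_0$ and is
still smooth over $\Omega$.

Choose a tube $W\subset U\ssm E$ of radius $\delta$ that contains $N_2$. We
take it so thin that, for some neighbourhood $N_0$ of $B_0$ in $A$, the map
$\Theta$ is straight on all of $W\cap\pr\inv(N_0)$. Fix $\eps>0$ with
$|\eps r|<\delta$, and put
\[
 q_\lambda(\beta)=(1-\lambda)\beta+\lambda(\pr\beta+\eps r).
\]
By Lemma~\ref{chart}(2), $q_\lambda$ maps $\Delta_\tall\cap W$ and each
$S_i\cap W$ into themselves. Hence the maps
$\beta\mapsto\theta_{q_\lambda(\beta)}$ satisfy~\eqref{theta} and define an
isotopy over $W$. Since $\pr\circ q_\lambda=\pr$, this isotopy is stationary
over $\pr\inv(N_0)$. It ends at $\beta\mapsto g(\pr\beta)$, where
$g(a)=\theta_{a+\eps r}$. The point $a+\eps r$ lies in every $S_i$, so $g$
takes values in $\calH$; and $g$ is standard near $B_0$.

Continue the isotopy with the homotopy given by Lemma~\ref{compress} for the
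pair $B_0\subset N_2$. After shrinking $W$ and $N_0$, we have an isotopy over
$W$ from $\Theta$ to a straight map, which is stationary over $\pr\inv(N_0)$.
Cut it off with a function that equals $1$ near $N_1$ and has compact support
in $W\cap\pr\inv(\Int N_2)$. The resulting map is straight near $N_1$. It
equals $\Theta$ near $B_0$, near $B\ssm N_2$, and near $E$, and these three
sets lie in $\Omega$. Since $B\subset N_1\cup B_0\cup(B\ssm N_2)$, it is
smooth near $E\cup B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smoothing}]
We have $Z_{-1}=\emptyset$ and $Z_{\dim T}=\Delta$. So it suffices to show
that if $\Theta$ is smooth near $Z_{d-1}$, then it is isotopic to a map that
is smooth near $Z_d$.

Let $X$ be the set of points of $Z_d$ near which $\Theta$ is not smooth. It
is closed in $O$, and $\dim V_\alpha=d$ for all $\alpha\in X$. Choose a
countable family of balls $U_j$, locally finite in $O$ and centered at points
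$\alpha_j\in X$, such that smaller concentric open balls $U_j'$ cover $X$.
We take them small enough that Proposition~\ref{local} applies and, by
Lemma~\ref{strata}, that
$Z_d\cap U_j=(\alpha_j+V_{\alpha_j})\cap U_j$. Put
\[
 B_j=Z_d\cap\overline{U_j'},\qquad
 E_0=Z_d\ssm\bigcup_jU_j',\qquad E_j=E_{j-1}\cup B_j .
\]
The set $E_0$ is closed, and $\Theta$ is smooth near it. Apply
Proposition~\ref{local} to $E_{j-1}$ and $B_j$ for $j=1,2,\dots$ in turn.
Near each point of $O$ only finitely many of these isotopies are not
stationary. So they concatenate to one isotopy, whose final map is smooth
near $\bigcup_jE_j=Z_d$.
\end{proof}

\section*{Part II: Classification}

\section{Paintings and homeomorphisms}\label{sec:paintings}

The first lemma is proved as in the tall case \cite[Proposition~2.2]{KT03}.

\begin{Lemma}\label{trivial}
For a complexity one space, $Q_\tall\to\Delta_\tall$ is a trivial oriented
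surface bundle, and any two trivializations give equivalent paintings. If the
space is not tall, the fibre is a sphere.
\end{Lemma}

\begin{proof}
Lemma~\ref{chart} gives local triviality and the last claim. Since
$\Delta_\tall$ is convex, the bundle is trivial. For the same reason, the
family of homeomorphisms that compares two trivializations is homotopic to a
constant family.
\end{proof}

The next proof follows the usual argument for the covering homotopy theorem.

\begin{Lemma}\label{ambient}
Let $S$ be a skeleton over an open set $O$, and let
$f_\lambda\colon S\to\Sigma$ be a homotopy through paintings. Then there is a
continuous map $\theta\colon O\to\Homeo^+(\Sigma)$ with
$\theta_{\mu(s)}(f_0(s))=f_1(s)$ for all $s\in S$.
\end{Lemma}

\begin{proof}
Fix $\alpha\in O$ and $\lambda_0\in[0,1]$. The map $\mu$ is proper and, by
Lemma~\ref{model}, locally injective on $S$. So over a small neighbourhood
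$U$ of $\alpha$, the skeleton is a finite disjoint union of pieces that $\mu$
identifies with closed subsets $S_i\subset U$ containing $\alpha$. If $U$ and
an interval $I$ about $\lambda_0$ are small, the maps $f_\lambda$ with
$\lambda\in I$ send the pieces into disjoint open discs. By the Tietze
theorem they extend to maps $q_i$ from $U\times I$ to those discs.
Evaluation from $\Homeo^+(\Sigma)$ to the configuration space has local
sections. So, after shrinking $U$ and $I$, there is a continuous
$g\colon U\times I\to\Homeo^+(\Sigma)$ with
$g(\beta,\lambda)(q_i(\alpha,\lambda_0))=q_i(\beta,\lambda)$ for all $i$.
Over $\beta$, the map $g(\beta,\lambda)g(\beta,\lambda')\inv$ carries
$f_{\lambda'}$ to $f_\lambda$.

Composing such maps along a subdivision of $[0,1]$, we obtain a neighbourhood
$U$ of $\alpha$ and a continuous $g_U\colon U\times[0,1]\to\Homeo^+(\Sigma)$
such that $g_U(\beta,\lambda)$ carries $f_0$ to $f_\lambda$ over $\beta$.
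Take a locally finite cover of $O$ by such sets $U_1,U_2,\dots$ and a
subordinate partition of unity $\kappa_j$. Put
$\lambda_j=\kappa_1+\dots+\kappa_j$, and now let $\lambda_0=0$. The map
\[
 \theta^j_\beta=g_{U_j}(\beta,\lambda_j(\beta))\circ
 g_{U_j}(\beta,\lambda_{j-1}(\beta))\inv
\]
extends continuously by the identity outside $U_j$. The locally finite
product $\theta_\beta=\cdots\circ\theta^2_\beta\circ\theta^1_\beta$ carries
$f_0$ to $f_1$.
\end{proof}

\section{Recovering the short orbits}\label{sec:short}

\begin{Lemma}\label{recover}
Let $Y$ and $Y'$ be short models at $\alpha$. Suppose that over a ball $U$
centered at $\alpha$ they have the same moment image, the same
Duistermaat--Heckman function, and isomorphic skeleta. Then $Y=Y'$ up to the
order of the coordinates.
\end{Lemma}

\begin{proof}
The vectors $(u_k,\xi_k)$ determine the model, since $H$ is the preimage of
$T$ under the embedding $(S^1)^{h+1}\to T\times S^1$ that they define. We
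show that $Y$ and $Y'$ have the same vectors, up to order, the sign of $\xi$,
and a change of splitting. By homogeneity, the two moment images $C$ and the
two functions $\rho$ agree everywhere.

By Lemma~\ref{model}(1), the $u_k$ with $k\in I_0$ are the primitive inward
normals to those facets of $C$ on which $\rho$ does not vanish identically.
So they are the same for both models.

By Lemma~\ref{model}(3,4), the components of the skeleton over $U$ are the
nonempty sets $S^\pm\cap U$. After replacing $\xi'$ by $-\xi'$ if necessary,
the isomorphism of skeleta takes $S^+$ to $(S')^+$ and $S^-$ to $(S')^-$. We
claim that, after reindexing, there is $b_+\in\ell$ with
\begin{equation}\label{shear}
 I_+'=I_+,\qquad \xi_k'=\xi_k,\qquad u_k'=u_k+\xi_kb_+
 \quad\text{for all }k\in I_+.
\end{equation}
If $S^+$ is empty, then $\xi^+$ and $(\xi')^+$ are standard basis vectors,
and the claim is clear. Otherwise, consider the orbits of $S^+$ whose
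stabilizer has the largest dimension. They are those for which $z_k=0$
exactly when $k\in I_+\cup I_0$, and such orbits occur over $U$. Their label
is given by the group $H_+=H\cap(S^1)^{I_+\cup I_0}$ acting on
$\C^{I_+\cup I_0}$, and the isomorphism matches it with the corresponding
label in $Y'$. The natural map
\[
 T\times_{H_+}(S^1)^{I_+\cup I_0}\to G
\]
is injective, hence is an isomorphism of tori of equal dimension. We
therefore get an isomorphism $G\to G'$ that is the identity on $T$ and
matches the coordinate circles indexed by $I_+\cup I_0$ with those indexed by
$I'_+\cup I'_0$. It respects the projections to $S^1$, because each
projection is the unique character with kernel $T$ that is non-negative on
these circles. On lattices it thus has the form $(u,n)\mapsto(u+nb_+,n)$,
which proves~\eqref{shear}.

In the same way, $\xi'_k=\xi_k$ and $u_k'=u_k+\xi_kb_-$ for all $k\in I_-$
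and some $b_-\in\ell$. Now~\eqref{m} gives
\[
 \rho_{Y'}(\beta)-\rho_Y(\beta)=\langle\beta-\alpha,b_+-b_-\rangle .
\]
The left side vanishes on $C$, which has nonempty interior. So $b_+=b_-$, and
the two systems of vectors differ by a change of splitting.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{existence}(1)]
Over a ball that misses $\Delta_\short$ the space is tall, so
Theorem~\ref{KT}(3) applies. Over a small ball about a short value it is
isomorphic to a short model, so Lemma~\ref{model}(1) applies. Thus $\rho$ is
continuous, it vanishes exactly on $\Delta_\short$, and (T) and (S) hold. The
statement about the genus is in Lemma~\ref{trivial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniqueness}]
Clearly (a) implies (b). The tall part has full measure, its moment image is
dense in $\Delta$, and it determines the genus and the painting. So (b)
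implies (c).

Assume (c). Then the two spaces have the same sets $\Delta_\tall$ and
$\Delta_\short$. Identify both $Q_\tall$ and $Q'_\tall$ with
$\Delta_\tall\times\Sigma$, and identify the skeleta, in such a way that the
two paintings are homotopic through paintings. Lemma~\ref{ambient}, with
$O=\calT\ssm\Delta_\short$, gives a homeomorphism
$(\beta,p)\mapsto(\beta,\theta_\beta(p))$ that extends the isomorphism of
skeleta. It preserves all labels, since the labels of the other tall orbits
depend only on $\Delta$. Because the maps $\mu$ are proper and the short
fibres are points, it extends to a homeomorphism $Q\to Q'$. By
Lemma~\ref{recover} the extension preserves the labels of the short orbits.
This gives (d).

Finally, (d) implies (a) by Theorem~\ref{smoothing} and
Theorem~\ref{KT}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence}(2)]
Put $\Delta_\short=\rho\inv(0)$ and $\Delta_\tall=\Delta\ssm\Delta_\short$.
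Let $Q$ be obtained from $\Delta\times\Sigma$ by collapsing
$\{\alpha\}\times\Sigma$ to a point for each $\alpha\in\Delta_\short$. Label
that point by the model in (S), which is unique by Lemma~\ref{recover}. Give
$(\mu(s),f(s))$ the label of $s\in S$. Give every other point the
non-exceptional label of the Delzant cone in (T). This makes $Q$ a labelled
space over $\calT$. We construct a smooth structure on it.

\emph{Local pieces.} Let $\alpha\in\Delta$. Over a small ball $U$ centered at
$\alpha$ there is a complexity one space $M_U$ that realizes the triple
$(\Delta,\rho,S)$ and has the genus of $\Sigma$. For tall $\alpha$ this is
Theorem~\ref{KT}(3); for short $\alpha$ we restrict the model. Shrink $U$ and
take a chart for $M_U$ as in Lemma~\ref{chart}, identifying its surface with
$\Sigma$. Then $S|_U=\bigsqcup S_i$ has two paintings: $f$, and the painting
that sends $S_i$ to $p_i$.

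All the $S_i$ are star-shaped about one point $\alpha+\eps r$. Precomposing
$f$ with the linear contraction to that point is a homotopy through
paintings, because the contraction is given by the same map of $\ft^*$ on
every $S_i$. It ends at a painting that sends the $S_i$ to distinct points.
The configuration space of $\Sigma$ is connected, so our two paintings are
homotopic through paintings. As in the previous proof, Lemmas~\ref{ambient}
and~\ref{recover} now give a labelled homeomorphism $h_U\colon M_U/T\to Q|_U$.

\emph{Overlaps.} Choose a countable family of such balls $U_j$, locally
finite in $\calT$, and closed balls $B_j\subset U_j$ whose interiors cover
$\Delta$. Write $h_j=h_{U_j}$. We modify $h_1,h_2,\dots$ in turn so that
$h_i\inv h_j$ is smooth near $B_i\cap B_j$ for all $i<j$.

Suppose that this has been done for the indices less than $j$. By compactness
there are open balls $W_i$ with $B_i\subset W_i\subset U_i$, for $i<j$, over
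whose pairwise intersections the transition maps are smooth. They define a
smooth structure on $Q|_W$, where $W=\bigcup_{i<j}W_i$. By
Theorem~\ref{smoothing}, $h_j$ is isotopic over $W\cap U_j$ to a
$\Phi$-diffeomorphism. Cut this isotopy off, by Lemma~\ref{cutoff}, with a
function that equals $1$ near $B_j\cap\bigcup_{i<j}B_i$ and has compact
support in $W\cap U_j$. The resulting map is the new $h_j$.

\emph{Gluing.} Over the interiors of the $B_j$, the maps $h_i\inv h_j$ now
form a cocycle of $\Phi$-diffeomorphisms. Complete the cover of $\calT$ by
balls that miss $\Delta$. Theorem~\ref{KT}(2) gives a complexity one space
$M$ over $\calT$ with moment image $\Delta$ and Duistermaat--Heckman function
$\rho$. The $h_j$ fit together to a labelled homeomorphism $M/T\to Q$. Since
$Q_\tall=\Delta_\tall\times\Sigma$, with the skeleton embedded by $(\mu,f)$,
the painting of $M$ is equivalent to~$f$.
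\end{proof}

\begin{proof}[Proof of Corollary~\ref{rigid}]
Suppose that there is a labelled homeomorphism between the quotients. Then
the two spaces have the same moment image and the same models. By (T) and
(S), the difference of their Duistermaat--Heckman functions is locally affine
on the convex set $\Delta$, and it vanishes near the short values. So it is
zero, and Theorem~\ref{uniqueness}(d) applies. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{six}]
The preimage of a vertex of $\Delta$ is an isolated fixed point. So $\rho$
vanishes somewhere, and every space with this $\rho$ has genus zero. By
Theorem~\ref{uniqueness}, it is enough to show that any two paintings
$S\to S^2$ are homotopic through paintings.

Since stabilizers are connected, an exceptional orbit is either a fixed point
or lies on a two-sphere that is fixed by a subcircle. Hence $S$ is a locally
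finite graph. By hypothesis, only finitely many fibres of $\mu|_S$ have more
than one point; subdivide so that all their points are vertices. On each such
fibre, join the two paintings by a path in the configuration space of $S^2$.
At every other vertex, join them by any path. Since $S^2$ is simply
connected, these paths extend to a homotopy over the edges, and this is a
homotopy through paintings.
\end{proof}

\end{document}
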